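# A Modular Zilber–Pink Theorem with Derivatives for Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pila has proposed a conjecture of Zilber–Pink type for the map $J=(j,j',j'')$. I prove it for all complex algebraic curves in $\mathbb C^{3n}$ and all $n$, in a form stronger than the one conjectured. It follows that a variety of any dimension with Hodge generic projection has only finitely many non-degenerate atypical subvarieties of codimension one. The proof is unconditional. It uses point-counting and Runge's method to show that the Galois orbits of the exceptional points have bounded size.

## 1. Introduction

A *special* subvariety of $\mathbb C^n$ is a component of a set defined by modular equations $\Phi_N(x_i,x_k)=0$ and by setting some coordinates equal to singular moduli. A set lying in no proper special subvariety is *Hodge generic*. The Zilber–Pink conjecture predicts that a Hodge generic curve has only finitely many points on special subvarieties of codimension at least 2.

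This is known for asymmetric curves (Habegger and Pila [HP1]), for curves through $(\infty,\dots,\infty)$ (Daw and Orr [DO]), and for $n=3$ (Papas [Pa]). For $n\ge4$ it remains open. This paper settles the corresponding problem with derivatives for every $n$.

### 1.1 Special sets for $J$

Let $\mathcal H$ be the upper half plane, and let $J:\mathcal H^n\to\mathbb C^{3n}$ be $(j,j',j'')$ in each coordinate. An *$\mathcal H$-special* set $G\subseteq\mathcal H^n$ is one defined by relations $\tau_k=g\tau_i$ with $g\in\mathrm{GL}_2^+(\mathbb Q)$, and by setting some coordinates equal to quadratic points.

Write $\langle\langle G\rangle\rangle$ for the $\overline{\mathbb Q}$-Zariski closure of $J(G)$. The components of such sets are called *$J$-special*. If $S$ is $J$-special, a component of $V\cap S$ is *atypical* when its dimension exceeds $\dim V+\dim S-3n$.

**Conjecture 1.1** (Pila, "Modular Zilber–Pink with Derivatives"; see [As]). *For every variety $V\subseteq\mathbb C^{3n}$ there are finitely many proper $\mathcal H$-special sets $G$ with the following property. Every point of $J(\mathcal H^n)$ on an atypical subvariety of $V$ lies in $\langle\langle\gamma G\rangle\rangle$ for one of these $G$ and some $\gamma\in\mathrm{SL}_2(\mathbb Z)^n$.*

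Spence [Sp] proved the André–Oort part of this conjecture, assuming the algebraic independence of CM periods. A proof of that independence has since been announced [O2]; I do not use it. Aslanyan [As] proved functional versions of the conjecture.

### 1.2 Results

Let $\pi:\mathbb C^{3n}\to\mathbb C^n$ be the projection onto the $j$-coordinates, and put
$$\mathcal B=\{(x,y,z)\in\mathbb C^3: x(x-1728)y\ne0\}.$$
Then $J(\tau)\in\mathcal B$ unless $j(\tau)\in\{0,1728\}$.

**Theorem 1.2.** *Let $V\subseteq\mathbb C^{3n}$ be an irreducible complex curve with $\pi(V)$ Hodge generic. Then only finitely many points of $V\cap\mathcal B^n$ lie on a proper $J$-special variety.*

The points need not lie in $J(\mathcal H^n)$. The restriction to $\mathcal B^n$ cannot be dropped: if $\Phi_N(x_1,x_2)=0$, then $(x_1,0,0,x_2,0,0)$ lies on a proper $J$-special variety.

**Corollary 1.3.** *Conjecture 1.1 holds for all curves.*

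*Proof.* Let $V$ be an irreducible curve. Its atypical subvarieties project into a finite union of proper special varieties. This is trivial if $\pi(V)$ is not Hodge generic. Otherwise it follows, for the points in $J(\mathcal H^n)$, from Theorem 1.2 on adding the hyperplanes $x_i=0$ and $x_i=1728$. The preimage of such a union under $j$ consists of finitely many $\mathrm{SL}_2(\mathbb Z)^n$-orbits of proper $\mathcal H$-special sets. ∎

**Corollary 1.4.** *Let $V\subseteq\mathcal B^n$ be irreducible, of any dimension, with $\pi(V)$ Hodge generic. Then only finitely many irreducible divisors of $V$ lie in a proper $J$-special variety. In particular, the $J$-special varieties of codimension 2 together give only finitely many atypical subvarieties of $V$.*

*Proof.* There are at most countably many such divisors. A very general one-dimensional linear section of $V$ is irreducible and has Hodge generic projection. It meets each of the divisors and avoids their pairwise intersections. Apply Theorem 1.2 to it. ∎

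The substance of Theorem 1.2 is a statement about isogenies. Let $E_1,E_2$ be elliptic schemes over a smooth irreducible complex curve $C$, with $j$-invariants $j_1,j_2$. Let $\mathcal F$ be the rank 3 bundle of linear maps $H^1_{dR}(E_2)\to H^1_{dR}(E_1)$ that preserve the Hodge filtration.

**Theorem 1.5.** *Suppose that $(j_1,j_2)(C)$ is Hodge generic, and let $R$ be a nonzero algebraic linear form on $\mathcal F$. Then only finitely many $P\in C$ admit a cyclic isogeny $\phi:E_{1,P}\to E_{2,P}$ with $R(\phi^*)\in\mathbb Z$.*

Neither the degree $N$ of $\phi$ nor the integer $c=R(\phi^*)$ is restricted.

These results fall short of Conjecture 1.1 in higher dimension. They do not give the classical conjecture for a curve $C\subseteq\mathbb C^n$, which corresponds to $V=\pi^{-1}(C)$. The proof is ineffective.

### 1.3 The method

Counting shows that an exceptional point has degree $N^{o(1)}$. Its height is then at least $N^{1/2-o(1)}$, so some conjugate lies exponentially close to a cusp. Transcendence estimates at that conjugate force $|c|$ to be much larger than $\sqrt N$.

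But $c$ is the same for all conjugates. Hence *every* conjugate lies near a cusp or a pole of $R$. I show that there is room for only boundedly many conjugates near each such point. A theorem of Cadoret and Tamagawa then gives finiteness.

Several tools are adapted from elsewhere.

- The determinant in Section 3 follows Bombieri and Pila [BoP].
- Runge's method on modular covers follows Bilu and Parent [BiP].
- Comparing conjugates near one point goes back to André [An1, Ch. X]. Proposition 4.4 was suggested by the use of conjugates and of Hasse principles in several variables in [O1] and [Pa], though I use finite covers in place of $G$-functions.
- Lemma 5.1 quantifies a theorem of Bertrand [Be] by the method of Nesterenko [Ne].

Section 2 reduces Theorem 1.2 to Theorem 1.5. Section 3 contains the counting, Section 4 Runge's method, and Section 5 the transcendence estimates. Section 6 completes the proof over $\overline{\mathbb Q}$, and Section 7 extends it to $\mathbb C$.

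## 2. From Derivatives to Isogenies

For $(x,y,z)\in\mathcal B$ put
$$e_4=\frac{y^2}{x(x-1728)},\qquad e_6=-\frac{e_4y}{x},\qquad e_2=\frac{6z}{y}-\frac{4y}{x}-\frac{3y}{x-1728}.$$
These define an elliptic curve of invariant $x$ and two de Rham classes:
$$Y^2=4X^3-\frac{e_4}{12}X+\frac{e_6}{216},\qquad \omega=\frac{dX}{Y},\qquad \eta=\Big(X-\frac{e_2}{12}\Big)\omega .$$
The cup product is $\langle\omega,\eta\rangle=1$.

Write $\mathbf E_k$ for the normalised Eisenstein series. At $J(\tau)$, Ramanujan's equations give $e_k=(2\pi i)^{k/2}\mathbf E_k(\tau)$. So the curve is $\mathbb C/(\mathbb Z+\mathbb Z\tau)$. On the cycles $1,\tau$, the periods of $\omega$ are $(\rho,\rho\tau)$ and those of $\eta$ are $(0,\rho)$, where $\rho^2=2\pi i$.

**Lemma 2.1.** *Let $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be a primitive integer matrix of determinant $N>0$, and let $G=\{(\tau,g\tau)\}$. At every point of $\langle\langle G\rangle\rangle\cap\mathcal B^2$ there is a cyclic $N$-isogeny $\phi$ with $\langle\eta_1,\phi^*\eta_2\rangle=c$.*

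*Proof.* The condition is Zariski closed over $\mathbb Q$, since the scheme of cyclic $N$-isogenies is finite over $\mathcal B^2$. So it is enough to check it at $J(\tau,g\tau)$. Multiplication by $N/(c\tau+d)$ takes the cycle $1$ to $a-c\cdot g\tau$, so $\int_1\phi^*\eta_2=-c\rho$. Hence
$$\langle\eta_1,\phi^*\eta_2\rangle=\frac1{2\pi i}\Big(\int_1\eta_1\int_\tau\phi^*\eta_2-\int_\tau\eta_1\int_1\phi^*\eta_2\Big)=c.\qquad∎$$

**Lemma 2.2.** *Let $V\subseteq\mathcal B$ be an irreducible curve on which $x$ is nonconstant. Then only finitely many points of $V$ lie on some $\langle\langle\tau\rangle\rangle$ with $\tau$ quadratic.*

*Proof for $V$ over $\overline{\mathbb Q}$.* For $\beta\in\mathbb C$, consider the dominant map
$$F_\beta=\big(x,(e_2-\beta)e_4/e_6\big):\mathcal B\to\mathbb C^2.$$
Take the characteristic polynomial of its second coordinate for the extension $\overline{\mathbb Q}(V)/\overline{\mathbb Q}(x)$. This gives an algebraic family of plane curves $Z_\beta\supseteq F_\beta(V)$.

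If $\tau$ is quadratic, so is $\beta=6i/\operatorname{Im}\tau$, and $F_\beta(J(\tau))$ is algebraic [Ma, Appendix]. Thus $F_\beta$ is constant on $\langle\langle\tau\rangle\rangle\cap\mathcal B$. If this set meets $V$, then $J(\tau)\in F_\beta^{-1}(Z_\beta)$.

Now apply [Sp, Theorem 4.1] with $n=1$. It says that, in a family of proper subvarieties of $\mathbb C^3$ over $\overline{\mathbb Q}$, the members with parameters of bounded degree together contain $J(\tau)$ for only finitely many $\mathrm{SL}_2(\mathbb Z)$-orbits of quadratic $\tau$. So $x$ takes only finitely many values at the points in question. ∎

Every proper $\mathcal H$-special set has a constant quadratic coordinate or satisfies a relation $\tau_k=g\tau_i$. So Theorem 1.2 follows from these lemmas and Theorem 1.5, applied with $R(\Phi)=\langle\eta_i,\Phi\eta_k\rangle$.

For the proof of Theorem 1.5, we may assume that $(j_1,j_2)$ is nonconstant. We may also pass to a finite cover of $C$ and remove finitely many points. So assume that $R$ is nowhere zero, that $j_i\ne0,1728$ on $C$, and that both $E_i$ are semistable over the completion $\overline C$.

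A *cusp* is a pole of $j_1$ or $j_2$ in $\overline C$. It is *double* if it is a pole of both. Let $\Sigma(N,c)$ be the set of $P\in C$ admitting a cyclic $N$-isogeny with $R(\phi^*)=c$.

## 3. Point-Counting

Cover $\overline C(\mathbb C)$ by finitely many small discs, and replace the disc around each cusp by two sectors. On each of these charts choose oriented homology bases of $E_1$ and $E_2$. Whenever $E_i$ degenerates, take its vanishing cycle as the first basis vector. We work on one chart at a time.

The period maps $\Pi_i(P):H^1_{dR}(E_{i,P})\to\mathbb C^2$ are definable in $\mathbb R_{\rm an,exp}$. For $m\in\mathrm{SL}_2(\mathbb R)$ put $\Phi(P,m)=\Pi_1^{-1}m\Pi_2$, and for $\kappa\in\mathbb R$ put
$$X_\kappa=\{(P,m):\Phi(P,m)\in\mathcal F_P,\ R(\Phi(P,m))=\kappa\}.$$
A point $P\in\Sigma(N,c)$ gives $(P,m)\in X_{c/\sqrt N}$ with $\sqrt N\,m$ integral. The first row of $\sqrt N\,m$ is the image under $\phi$ of the first basis cycle. The entries of $\sqrt N\,m$ are $N^{O(1)}$ by [HP1, Lemma 5.2].

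**Lemma 3.1.** *Let $\Gamma\subseteq\mathrm{SL}_2(\mathbb C)$ have dimension at most 1 and be defined by equations of degree at most $D$. Then the number of $P$ with $(P,m)\in X_\kappa$ for some $m\in\Gamma$ is $O_D(1)$, uniformly in $\Gamma$ and $\kappa$.*

*Proof.* By o-minimality it suffices to show that each such set is finite. If not, there is a real analytic arc of pairs $(P,m)$ with $P$ nonconstant. Complexify it. Then $m$ and $\Phi$ become holomorphic germs on $C$ with $m\Pi_2=\Pi_1\Phi$.

Over $\mathbb C(C)$, the entries of $m$ have transcendence degree at most 1. So do those of $\Phi$, which lies on the curve $\det=1$, $R=\kappa$ in $\mathcal F$. Hence the entries of $\Pi_1,\Pi_2$ have transcendence degree at most $3+2=5$, or at most 2 if one $E_i$ is isotrivial.

This transcendence degree equals the dimension of the algebraic monodromy group. That dimension is 6 in the first case and 3 in the second, a contradiction. ∎

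**Proposition 3.2.** *For every $\epsilon>0$ we have $\#\Sigma(N,c)\ll_\epsilon N^\epsilon$, uniformly in $c$.*

*Proof.* I use the following form of the Pila–Wilkie theorem [HP2, Corollary 7.2]. For a definable family and $\epsilon>0$ there is a constant $C_\epsilon$ as follows. Suppose a member contains pairs $(g,P)$, with $g$ rational of multiplicative height at most $T$, involving more than $C_\epsilon T^\epsilon$ distinct $P$. Then it contains a definable path along which $g$ is semialgebraic and $P$ is nonconstant.

Apply this to the sets $\{(g,P):(P,g/\sqrt N)\in X_\kappa\}$, with $N$ and $\kappa$ as real parameters. Lemma 3.1 excludes such a path. ∎

When $c$ is large we can do better away from the cusps.

**Proposition 3.3.** *Let $\Omega\subseteq\overline C(\mathbb C)$ be compact and contain no cusp. If $N$ is large and $|c|\ge N^{7/10}$, then $\#(\Sigma(N,c)\cap\Omega)=O_\Omega(1)$.*

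*Proof.* It is enough to treat a small disc around a point $s\in\Omega$, with local parameter $t$. We have $|\kappa|\ge N^{1/5}$.

The $m$ with $\Phi(P,m)\in\mathcal F_P$ form a circle
$$m=\zeta A+\zeta^{-1}\overline A,\qquad|\zeta|=1,$$
where $A$ is a convergent power series in $t,\bar t$. In particular $m$ is bounded. So the disc contains no point of $\Sigma(N,c)$ unless $R$ has a pole at $s$, say of order $a\ge1$. The equation $R=\kappa$ and its complex conjugate then read
$$t^a=\kappa^{-1}(\zeta B_1+\zeta^{-1}B_2),\qquad \bar t^{\,a}=\kappa^{-1}(\zeta^{-1}\overline B_1+\zeta\overline B_2),\tag{3.1}$$
with $B_1,B_2$ convergent series in $t,\bar t$.

Any such series is a combination of the $t^i\bar t^{\,k}$ with $i,k<a$, plus multiples of $t^a$ and $\bar t^{\,a}$. Substitute (3.1) into those multiples, and repeat $10D$ times. Each monomial of degree at most $D$ in the entries of $m$ then takes the form
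$$\sum_{i,k<a}\ \sum_{|l|\le11D}b_{ikl}\,t^i\bar t^{\,k}\zeta^l+O_D(N^{-2D}).$$
The coefficients $b_{ikl}$ are $O_D(1)$, and they depend on $\kappa$ but not on the point.

Choose two entries of $m$. Evaluate the $M=\binom{D+2}2$ monomials of degree at most $D$ in them at any $M$ of our points, and let $\Delta$ be the determinant. Fix $D$ so large that $a^2(22D+1)\le M/2$.

The matrix is within $O(N^{-2D})$ of a bounded matrix of rank at most $M/2$. So $\Delta=O(N^{-DM})$. On the other hand, $N^{e/2}\Delta$ is an integer for some $e\le DM$. Hence $\Delta=0$ for large $N$.

Thus each pair of entries of $m$ satisfies one nonzero equation of degree at most $D$, common to all our points. These equations define a set of dimension at most 1, and Lemma 3.1 applies. ∎

## 4. Runge's Method

Until the end of Section 6, all the data and the cusps are defined over a number field $K\subseteq\mathbb C$. Heights are absolute and logarithmic.

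Suppose that Theorem 1.5 fails. By André's theorem [An2], $C$ has only finitely many points at which both curves have CM. So there is a sequence of non-CM points $P\in\Sigma(N,c)$ with $N\to\infty$. Put
$$d=[K(P):K],\qquad h=1+h(j_1(P)).$$
Call a quantity *small* if it is at most $N^{o(1)}$ along the sequence.

All $K$-conjugates of $P$ lie in $\Sigma(N,c)$, so $d$ is small by Proposition 3.2. The Masser–Wüstholz estimate, in the form of [GR, Théorème 1.4], gives
$$N\ll d^2\big(1+h(j_i(P))+\log d\big)^2\qquad(i=1,2).$$
So neither $j_i$ is constant, and
$$h\ge N^{1/2-o(1)}.\tag{4.1}$$

Cadoret and Tamagawa [CT, Theorem 1.1] prove the following for an $\ell$-adic representation of the fundamental group of a curve over $K$. If the geometric image has perfect Lie algebra, then only finitely many points of bounded degree have non-open Galois image. Applying this to the 2-adic Tate module of $E_1\times E_2$ gives
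$$d\to\infty.\tag{4.2}$$
Our aim is to contradict (4.2).

### 4.1 Covers

Let $\ell\ge13$ be a prime not dividing $N$. Consider the finite étale cover of $(\mathbb A^1\setminus\{0,1728\})^2$ that classifies, up to sign, the isomorphisms $\theta:E_1[\ell]\to E_2[\ell]$ raising the Weil pairing to the $N$th power. It has degree $\nu=\#\mathrm{PSL}_2(\mathbb F_\ell)\ge\ell^3/3$.

Let $C_\ell$ be its pullback to $C$. Since $\operatorname{Hom}(E_{1,P},E_{2,P})=\mathbb Z\phi$, the isogeny $\phi$ lifts $P$ to a point $\tilde P\in C_\ell(K(P))$.

**Lemma 4.1.** *There are functions $f_1,\dots,f_\nu$ on this cover, defined over $\mathbb Q$ and integral over $\mathbb Z[j_1,j_2]$, such that:*

1. *they form a basis, over $\overline{\mathbb Q}(C)$, of the algebra of rational functions on $C_\ell$;*
2. *at every place, $|f_i|_v\le B_v\max(1,|j_1|_v,|j_2|_v)^4$, where $B_v=1$ for finite $v$ and $B_v=\ell^{O(1)}$ for infinite $v$.*

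*Proof.* Let $\iota$ denote a basis of $E[\ell]$. Consider the functions
$$f(E,\iota)=e(\iota)^r\,\Delta^{-2}\prod_{i=1}^{24}2\ell\,G_i(E,\iota),$$
where $e(\iota)$ is the Weil pairing of the basis, $\Delta$ is the discriminant, and the $G_i$ are weight one Eisenstein series attached to $\ell$-torsion points. The $q$-expansions show that $f$ is integral over $\mathbb Z[j]$ and that $|f|_v\le B_v\max(1,|j|_v)^2$.

By [KM], products of 24 such series span $M_{24}(\Gamma(\ell))$. A general fibre of $j$ on $X(\ell)$ is a divisor of the twelfth power of the Hodge bundle, whose $H^1$ vanishes. So the $f$ span all functions on such a fibre. The factors $e(\iota)^r$ separate the components.

It follows that the functions
$$\theta\mapsto\sum_\iota f(E_1,\iota)f'(E_2,\theta\iota)$$
span all functions on a general fibre of $C_\ell\to C$. Choose a basis among them. ∎

I will use three consequences.

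- The norm of $\sum X_if_i$ lies in $\mathbb Z[X,j_1,j_2]$. By (2) and Cauchy's estimate, it has degree and height $\ell^{O(1)}$. The same holds on a product of three covers.
- By the quantitative Eisenstein theorem [BB], the first $\ell^{O(1)}$ Puiseux coefficients of $f_i$ above a cusp have height $\ell^{O(1)}$.
- By Cramer's rule, a Galois-stable system of $\ell^{O(1)}$ linear equations of height $\ell^{O(1)}$, in $\ell^{O(1)}$ unknowns, has a basis of solutions over $K$ of height $\ell^{O(1)}$.

Let $r\le3$, and let $W\subseteq C^r$ be irreducible with no constant projection to $C$. There are $2r$ elliptic curves over the geometric generic point of $W$. Form a graph whose vertices are their isogeny classes, with one edge joining $E_1$ to $E_2$ for each factor of $C^r$. A double edge counts as a cycle.

**Lemma 4.2.** *Suppose the graph has no cycle and $\deg W\le B$, where $B\ge2$. Then the preimage of $W$ in $C_\ell^r$ is irreducible for all but $B^{O(1)}$ primes $\ell\nmid N$.*

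*Proof.* Let $\rho_1,\dots,\rho_{2r}$ be the monodromy representations, into $\mathrm{PSL}_2(\mathbb Z)$, of the smooth locus of $W$.

Under a dominant map of smooth varieties, the index of the image of the fundamental group is at most the number of components of the general fibre. For the maps below this number is $B^{O(1)}$. Neither $\mathrm{PSL}_2(\mathbb F_\ell)$ nor its square has a proper subgroup of index less than $\ell$. So, for $\ell>B^{O(1)}$, surjectivity modulo $\ell$ may be checked on the image of $W$.

In particular each $\rho_a$ is surjective modulo $\ell$. If two of the curves are isogenous, a cyclic isogeny between them therefore has degree prime to $\ell$. Their representations modulo $\ell$ then have the same kernel.

Take two non-isogenous curves, with invariants $x_a,x_b$. I claim that $(\rho_a,\rho_b)$ is surjective modulo all but $B^{O(1)}$ primes. This is clear if $x_a,x_b$ are algebraically independent. Otherwise they lie on a non-modular plane curve of degree $B^{O(1)}$, and we may work on that curve.

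Remove $B^{O(1)}$ points from the $x_a$-line, so that the curve is étale over the rest and avoids the values $0,1728,\infty$ in both coordinates. Choose generic polygonal loops generating the fundamental group of the punctured line, and lift them. This gives generators for the curve, each made of $B^{O(1)}$ lifted segments. By Bézout's theorem, $x_a$ and $x_b$ cross the real axis $B^{O(1)}$ times on each segment. So the images of the generators have word length $B^{O(1)}$ in $\mathrm{PSL}_2(\mathbb Z)$.

The monodromy is Zariski dense in $\mathrm{PSL}_2^2$, so the two adjoint representations have different characters. The algebra generated by their direct sum is spanned by words of length at most 18. On one such word, $(\operatorname{tr}\rho_a)^2-(\operatorname{tr}\rho_b)^2$ is a nonzero integer of size at most $\exp(B^{O(1)})$. It has $B^{O(1)}$ prime factors. Automorphisms of $\mathrm{PSL}_2(\mathbb F_\ell)$ preserve squared traces, so Goursat's lemma proves the claim.

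A subgroup of a product of non-abelian simple groups that surjects onto each pair of factors is the whole product. So the monodromy modulo $\ell$ has one factor $\mathrm{PSL}_2(\mathbb F_\ell)$ for each vertex. Such a factor acts transitively on the choices of $\theta$ for any one edge at its vertex, and it fixes the edges elsewhere. Rooting each tree and working outwards, we see that monodromy is transitive on the fibre. ∎

### 4.2 Double cusps

**Proposition 4.3.** *There is no double cusp.*

*Proof.* Suppose $s$ is one. Near $s$, Tate uniformisation embeds $\mu_\ell$ in both $E_i[\ell]$, canonically up to sign. Say that $\theta$ has *label* $b\in\mathbb F_\ell^\times/\pm1$ if it maps $\mu_\ell$ to $\mu_\ell$ by the power $\pm b$. The points of $\overline C_\ell$ above $s$ with label $b$ form a nonempty set $D_b$, defined over $K$.

Choose constants $\rho_v\ge1$, equal to 1 for almost all $v$, such that $\{\max_i|j_i|_v>\rho_v\}$ is a disjoint union of $v$-adic discs around the cusps. We may arrange that both Tate uniformisations hold on the disc around $s$.

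Suppose that $P$ lies in this last disc at a finite place. Then $\phi$ lifts to $z\mapsto z^r$ on $\mathbb G_m$ with $r\mid N$, so $\tilde P$ has label $\pm r$. The infinite places contribute $O(d)$ further labels. Since the number of divisors of $N$ is small, we can choose a small $\ell$ such that $C_\ell$ is irreducible and some label $b$ occurs at no place.

Consider functions $A=\sum p_if_i$, where the $p_i\in K(C)$ have poles only at $s$, of order at most $D$. Express the $p_i$ in monomials in finitely many fixed functions. There are $\nu D-O(\nu)$ unknowns. Requiring $A$ to have no pole outside $D_b$ imposes at most $(\nu-1)D+O(\nu)$ conditions. So for some $D=O(\nu)$ there is a nonconstant solution over $K$, with coefficients of height $\ell^{O(1)}$.

Where $\max_i|j_i|_v\le\rho_v$, Lemma 4.1 bounds $|A|_v$. The normalised sum of the logarithms of these bounds is $\ell^{O(1)}$. Above each disc, the maximum principle extends the bound to every sheet not meeting $D_b$. By the choice of $b$, the bound therefore holds at $\tilde P$ at every place.

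So $\xi=A(\tilde P)$ has height $\ell^{O(1)}$. The point $P$ is a zero of the norm of $A-\xi$, which is a nonzero function on $C$ of degree and height $\ell^{O(1)}$. Hence $h$ is small, contradicting (4.1). ∎

### 4.3 Conjugates near a cusp

**Proposition 4.4.** *Let $s$ be a cusp with local parameter $t\in K(C)$, and fix $\delta>0$. For large $N$, only $O(1)$ of the $K$-conjugates of $P$ in $C(\mathbb C)$ lie in the disc $|t|\le e^{-\delta h}$ around $s$.*

*Proof.* Say that $E_1$ degenerates at $s$. Then $E_2$ does not.

*Choice of three conjugates.* Let $W\subseteq C^3$ have no constant projection to $C$, and suppose its graph has a cycle, of length $l\in\{2,3\}$. The cycle gives a special subvariety of $\mathbb C^6$ of codimension $l$. This meets the image of $C^3$ in a component of dimension at least $4-l$ containing the image of $W$. Such a component is atypical and has no constant coordinate.

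By the weak Zilber–Pink theorem [PT, §7], all such components lie in finitely many proper special subvarieties. So, for a fixed $M_0$, the variety $W$ satisfies a relation $\Phi_M=0$ with $M\le M_0$, between coordinates from different factors.

Each point of $C$ is related in this way to only $O(1)$ others. So if the proposition fails, we can choose conjugates $P_1,P_2,P_3$ in the disc that satisfy no such relation. Put $\mathbf P=(P_1,P_2,P_3)$. Then Lemma 4.2 applies to every $W\ni\mathbf P$ with no constant projection.

*An auxiliary function.* Let $\ell\ge d^6$ be small. Inertia at $s$ acts trivially on $E_2[\ell]$ and by a unipotent element of order $\ell$ on $E_1[\ell]$. So the points of $\overline C_\ell$ above $s$ have ramification index $\ell$. They correspond to the nonzero elements of $\operatorname{Hom}(\mu_\ell,E_{2,s}[\ell])$, up to sign.

The lift $\tilde{\mathbf P}$ lies on the sheet of some triple $\tilde{\mathbf s}$ of these points. Galois acts on all three through the same element of $\mathrm{GL}_2(\mathbb F_\ell)$. So $\tilde{\mathbf s}$ has at most $\ell^4$ conjugates.

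Let $A=\sum a_{ikl}\,f_i\otimes f_k\otimes f_l$ on $C_\ell^3$. For a fixed $e$, the function $(t_1t_2t_3)^eA$ is a power series in the $t_i^{1/\ell}$ at each conjugate of $\tilde{\mathbf s}$. Put $T=\lfloor\ell^{2/3}/4\rfloor$. We require these series to contain no term $t_1^{n_1}t_2^{n_2}t_3^{n_3}$ with all $n_i<T$.

This gives at most $\ell^4(\ell T)^3<\nu^3$ conditions. So there is a nonzero solution over $K$ of height $\ell^{O(1)}$.

Since $-\log|t(P_i)|\ll dh$, Cauchy's estimate gives
$$\log|A(\tilde{\mathbf P})|\le\ell^{O(1)}+O(dh)-T\delta h .$$
The number $A(\tilde{\mathbf P})$ has degree $O(d^3)$ and height $O(h)+\ell^{O(1)}=O(h)$. As $T\gg d^4$ and $d\to\infty$, Liouville's inequality forces $A(\tilde{\mathbf P})=0$.

Let $Q_\ell$ be the norm of $A$. It is a polynomial in the six $j$-invariants, of degree and height $\ell^{O(1)}$, and it vanishes at $\mathbf P$.

*Descent.* Suppose $W\ni\mathbf P$ is irreducible, has small degree and height, and has no constant projection. Choose a small prime $\ell\ge d^6$, not dividing $N$, for which the preimage of $W$ is irreducible. The $f_i\otimes f_k\otimes f_l$ are then a basis of a field extension of $\overline{\mathbb Q}(W)$. So $Q_\ell$ does not vanish identically on $W$.

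By the arithmetic Bézout theorem, a component of $W\cap\{Q_\ell=0\}$ through $\mathbf P$ again has small degree and height. Starting from $C^3$, we reach in at most three steps such a variety with a constant projection. Then some $P_i$ has small height, contradicting (4.1). ∎

## 5. Periods at a Cusp

### 5.1 A $p$-adic estimate

**Lemma 5.1.** *Fix an embedding $K\subseteq\mathbb C_p$. Let $q,\varpi\in\mathbb C_p^\times$ with $|q|<1$, and suppose that $\lambda_4=\mathbf E_4(q)/\varpi^4$ and $\lambda_6=\mathbf E_6(q)/\varpi^6$ lie in $K$. If $L$ is large and $b_0,\dots,b_3\in K$ are not all zero and have height at most $L$, then*
$$|b_0+b_1\varpi+b_2\varpi^2+b_3\mathbf E_2(q)|\ge\exp(-L^{400}).$$

*Proof.* Write $\mathbf E=(\mathbf E_2,\mathbf E_4,\mathbf E_6)$. For large $D$, Siegel's lemma gives a nonzero integer polynomial $A$, of degree at most $D$ and height $O(D\log D)$, such that $F(z)=A(\mathbf E(z))$ has order $M\gg D^3$ at $0$. Nesterenko's multiplicity estimate [Ne, Theorem 3] gives $M\ll D^3$.

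The series $G=F/z^M\in\mathbb Z[[z]]$ has $|G(0)|\ge e^{-O(D\log D)}$. Expand $G(0)$ as a Taylor series about $q$. Some term must satisfy $|q^nG^{(n)}(q)/n!|\ge|G(0)|$, and then $n\ll D\log D$.

With $\vartheta=z\,d/dz$, we have
$$z^{M+n}G^{(n)}=\prod_{i<n}(\vartheta-M-i)F.$$
By Ramanujan's equations, $12^n$ times this equals $B_D(\mathbf E)$ for an integer polynomial $B_D$. It has degree $O(D\log D)$ and height $O(D\log^2D)$, and
$$-\log|B_D(\mathbf E(q))|\asymp D^3.$$

Suppose the lemma fails. I define a number $x$ and a polynomial map $\mathbf p$ as follows.

- If $b_3\ne0$, put $x=\varpi$ and $\mathbf p(X)=\big(-(b_0+b_1X+b_2X^2)/b_3,\ \lambda_4X^4,\ \lambda_6X^6\big)$.
- If $b_3=0$, let $\xi$ be the root of $b_0+b_1X+b_2X^2$ nearest to $\varpi$. Put $x=\mathbf E_2(q)$ and $\mathbf p(X)=(X,\lambda_4\xi^4,\lambda_6\xi^6)$.

In both cases $\mathbf p$ has height $O(L)$ and is defined over a field $K'$ of bounded degree. Also $|\mathbf p(x)-\mathbf E(q)|\le\exp(-L^{400}/4)$.

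For nonzero $f\in K'[X]$ put
$$\sigma(f)=\deg f+h(f),\qquad \Theta(f)=-\log\big(|f(x)|/\|f\|\big),$$
where $h(f)$ is the projective height and $\|f\|$ the Gauss norm. Then $\Theta$ is additive on products, and $\Theta(f)\ge-O(\deg f)$.

Let $D_1=\lfloor L^{100}\rfloor$. For $L^{20}\le D\le D_1$, the polynomial $g_D=B_D\circ\mathbf p$ is nonzero and satisfies
$$\sigma(g_D)\le D^{1.1},\qquad\Theta(g_D)\asymp D^3.$$
By Gelfond's lemma, the values of $\sigma$ on the irreducible factors of $g_{D_1}$ sum to $O(D_1^{1.1})$. So one factor $f$ satisfies
$$D_1^{1.9}\sigma(f)\ll\Theta(f)\ll D_1^3.$$

Choose $D\asymp\Theta(f)^{1/3}$ in the allowed range with $\Theta(g_D)\le\Theta(f)/2$. Then $f\nmid g_D$. Liouville's inequality for the resultant of $f$ and $g_D$ gives
$$\Theta(f)\ll\sigma(f)\sigma(g_D)\le\sigma(f)D_1^{1.1},$$
a contradiction. ∎

### 5.2 The leading term of $R$

Let $s$ be a cusp with local parameter $t\in K(C)$. We may suppose that $E_1$ degenerates there, since the dual isogeny acts by the adjugate of $\phi^*$, which depends linearly on $\phi^*$.

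After enlarging $K$, choose equations
$$E_i:\ Y^2=4X^3-\frac{a_i}{12}X+\frac{b_i}{216},$$
regular at $s$, with $a_1(s)=b_1(s)=1$ and with $E_{2,s}$ smooth. Put $\omega_i=dX/Y$, $\eta_1=(X-\frac1{12})\omega_1$ and $\eta_2=X\omega_2$. Write
$$\phi^*\omega_2=u\omega_1,\qquad\phi^*\eta_2=w\omega_1+(N/u)\eta_1 .$$
Then
$$R(\phi^*)=t^{-a}\big(\alpha_1u+\alpha_2w+\alpha_3N/u\big),$$
where $a=a_s\in\mathbb Z$, and the $\alpha_i$ are regular at $s$ and do not all vanish there.

Suppose a curve with such an equation is uniformised as $\mathbb G_m/q^{\mathbb Z}$, at any place. Its coefficients are then $\mathbf E_4(q)/\varpi^4$ and $\mathbf E_6(q)/\varpi^6$ for some $\varpi$. On $\mathbb G_m$, the coefficients of $dz/z$ in $\omega$ and $X\omega$ are $\varpi$ and $\mathbf E_2(q)/(12\varpi)$; call these their *residues*. For $\omega_1$ and $\eta_1$ the residues are $1+O(t)$ and $O(t)$.

Now let a conjugate of $P$ lie in a fixed small $v$-adic disc around $s$. I define numbers $u_0,w_0$ in two cases.

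*If $v$ is infinite,* let $\gamma\in H_1(E_{2,s},\mathbb Z)$ be the image under $\phi$ of the vanishing cycle. Put
$$u_0=\frac1{2\pi i}\int_\gamma\omega_2(s),\qquad w_0=\frac1{2\pi i}\int_\gamma\eta_2(s).$$
Let $y=-\log|t|$. The period ratio of $E_1$ has imaginary part $\asymp y$, so comparing areas gives $|\gamma|^2\asymp N/y$. Hence
$$|u_0|\asymp|\gamma|\asymp\sqrt{N/y},\qquad |w_0|\ll|\gamma|,\qquad|N/u_0|\asymp\sqrt{Ny}\ll N.\tag{5.1}$$

*If $v$ is finite,* both curves have multiplicative reduction at $P$, and so $E_{2,s}$ does too. Let $q,\varpi$ belong to $E_{2,s}$. The isogeny lifts to $z\mapsto z^r$ with $r\mid N$. Put
$$u_0=r\varpi,\qquad w_0=\frac{r\,\mathbf E_2(q)}{12\varpi}.$$

In both cases, taking residues of $\phi^*\omega_2$ and $\phi^*\eta_2$ gives $u=u_0(1+O(|t|_v))$ and $w=w_0+O(N|t|_v)$. Therefore
$$t^ac=\Lambda+O(N|t|_v),\qquad\Lambda=\alpha_1(s)u_0+\alpha_2(s)w_0+\alpha_3(s)N/u_0.\tag{5.2}$$

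**Lemma 5.2.** *Fix $v$ and $\delta>0$, and suppose that $|t|_v\le e^{-\delta h}$. Then $|\Lambda-c'|_v\ge\exp(-(\log N)^{O(1)})$ for every integer $c'$ with $|c'|\le N^{7/10}$.*

*Proof.* If $v$ is finite, apply Lemma 5.1 to $\varpi(\Lambda-c')$.

Let $v$ be infinite. If $\alpha_3(s)\ne0$, then (5.1) and (4.1) give $|\Lambda|\gg\sqrt{Ny}\ge N^{3/4-o(1)}$, which suffices.

If $\alpha_3(s)=0$, then $\Lambda\ne c'$, because $u_0$ and $w_0$ are algebraically independent [Ch, Ch. 7]. Moreover, $2\pi i(\Lambda-c')$ is a linear form in $2\pi i$ and the periods and quasi-periods of $E_{2,s}$, with coefficients in $K$ of height $O(\log N)$. These numbers are coordinates of a fixed period of a commutative algebraic group over $\overline{\mathbb Q}$. By Philippon and Waldschmidt [PW], a nonzero linear form in such coordinates, with coefficients in a fixed number field and of height at most $L$, is at least $\exp(-L^{O(1)})$. ∎

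**Proposition 5.3.** *For large $N$ we have $|c|>N^{7/10}$. If $a_s>0$ for some cusp $s$, then $\log|c|\gg h$.*

*Proof.* Let $s$ be any cusp. The height of $P$ relative to the divisor $s$ is $\gg h$.

Outside a fixed finite set of places, $P$ cannot reduce to $s$. Indeed, $s$ is not double, so exactly one of two isogenous curves would then have integral $j$-invariant. Hence some conjugate of $P$ lies in the disc $|t|_v\le e^{-\delta h}$ around $s$, at one of finitely many places, for a fixed $\delta>0$. We apply (5.2) and Lemma 5.2 there.

Suppose that $|c|\le N^{7/10}$.

- If $a>0$, then $|\Lambda|_v\ll N|t|_v$.
- If $a=0$, then $|\Lambda-c|_v\ll N|t|_v$.
- If $a<0$, then $|c|_v\ll N|t|_v$. So $c=0$, and again $|\Lambda|_v\ll N|t|_v$.

Each case contradicts Lemma 5.2, by (4.1). This proves the first claim.

If $a>0$, then (5.2) and Lemma 5.2 with $c'=0$ give $|c|_v\ge e^{\delta h/2}$. Since $c$ is an integer, $v$ is infinite and $\log|c|\gg h$. ∎

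## 6. Assembling the Proof

*Proof of Theorem 1.5 over $\overline{\mathbb Q}$.* The $d$ conjugates of $P$ over $K$ are points of $\Sigma(N,c)\subseteq C(\mathbb C)$, and $|c|>N^{7/10}$. By Proposition 3.3, all but $O(1)$ of them lie in fixed small discs around the cusps. Consider those near one cusp $s$. By (5.1) and (5.2), each satisfies
$$|c|\ll|t|^{-a}\sqrt{Ny}.\tag{6.1}$$

*Case $a<0$.* Then (6.1) gives $|c|\ll\sqrt N$. So there is no such conjugate.

*Case $a>0$.* Proposition 5.3 gives $\log|c|\gg h$. Since $\sqrt{Ny}\ll N$, (6.1) puts every such conjugate in a disc $|t|\le e^{-\delta h}$, with $\delta>0$ fixed. By Proposition 4.4 there are $O(1)$ of them.

*Case $a=0$.* Now (6.1) gives $y\gg c^2/N\ge N^{2/5}$. So $|\gamma|\ll N^{3/10}$ and $N|t|=o(1)$, and (5.2) becomes
$$c=\alpha_3(s)N/u_0+O(|\gamma|).$$
Multiplying by $u_0/c$ gives
$$u_0=\alpha_3(s)N/c+O\big(|\gamma|^2/|c|\big)=\alpha_3(s)N/c+O(N^{-1/10}).$$
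The number $u_0$ lies in a fixed lattice, so all these conjugates have the same $\gamma$. Their matrices $m$ therefore have the same first row, and so lie on one line in $\mathrm{SL}_2$. By Lemma 3.1 there are $O(1)$ of them.

Hence $d=O(1)$, contradicting (4.2). ∎

## 7. Arbitrary Fields of Definition

It remains to prove Theorem 1.5 and Lemma 2.2 over $\mathbb C$. Let $L$ be a field of definition, finitely generated over $\overline{\mathbb Q}$. Let $C_0\subseteq\mathbb C^2$ be the closure of the image of $C$.

Suppose first that $C_0$ is not defined over $\overline{\mathbb Q}$. Then it has only finitely many algebraic points, and any other $P\in\Sigma(N,c)$ gives a generic point of $X_0(N)$. As in [Pi], write $L$ as a finite extension of a rational function field and restrict to a general line. We obtain a curve of gonality $O([L(P):L])$ that dominates $X_0(N)$.

The gonality of $X_0(N)$ is $\gg N$ [Ab], so $[L(P):L]\gg N$. All $L$-conjugates of $P$ lie in $\Sigma(N,c)$, so Proposition 3.2 bounds $N$. Each $N$ accounts for only finitely many points.

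Suppose next that $C_0$ is defined over $\overline{\mathbb Q}$. Spread the data out over a $\overline{\mathbb Q}$-variety $T$ with function field $L$. There is a dense open $U\subseteq C_0\times T$ over which the spread-out curve is finite étale, the $E_i$ are smooth, and $R$ is regular and nowhere zero. Choose $t_0\in T(\overline{\mathbb Q})$ with $U_{t_0}\ne\emptyset$.

A point $P\in\Sigma(N,c)$ lies over an algebraic point $x\in C_0$. With finitely many exceptions, $x\in U_{t_0}$. The closure of $P$ is then finite over $U\cap(\{x\}\times T)$, so it has a point above $(x,t_0)$. The condition defining $\Sigma(N,c)$ is closed, so it holds at that point.

By Section 6, applied to the components of the fibre at $t_0$, only finitely many $x$ can occur. This proves Theorem 1.5.

The same specialisation, with $C_0=\mathbb A^1$, proves Lemma 2.2, because each $\langle\langle\tau\rangle\rangle$ is defined over $\overline{\mathbb Q}$. This completes the proof of Theorem 1.2. ∎
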